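\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
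\newcommand{\BdR}{B_{\mathrm{dR}}^+}

\title{Coleman power series in anticyclotomic towers\\ at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a quadratic field extension of $\Qp$. The local ring class fields of $K$ form the tower that underlies anticyclotomic Iwasawa theory at inert and ramified primes. At split primes, norm-coherent sequences in the analogous tower are interpolated by Coleman power series. We prove an interpolation theorem in the non-split case, for every $p$ and every $K$. Each norm-coherent sequence consists of the values, at quasi-canonical points, of a unique function on a supersingular annulus of $X_0(p)$. The functions that occur are the fixed points of a multiplicative Hecke operator, and so they do not depend on $K$. We also prove an explicit reciprocity law: the Taylor coefficients of the logarithm of this function are the dual exponentials of the anticyclotomic twists of the sequence.
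\end{abstract}

\noindent{\bf MS Classification 2020:} 11S31, 11R23, 11G15, 11S25

\section{Introduction}

Anticyclotomic Iwasawa theory studies units, Heegner points and Selmer groups along the ring class fields of $p$-power conductor of an imaginary quadratic field. Its local foundations depend on how $p$ decomposes. If $p$ splits, the completed ring class fields are described by a Lubin--Tate group of height one. Coleman's theorem \cite{Co79}, in the relative form of \cite[Ch.~I]{dS87}, attaches to every norm-coherent sequence a power series that interpolates it. The reciprocity laws of Wiles \cite{Wi78}, Bloch and Kato \cite{B.K} and Kato \cite{Ka93} then recover cohomological invariants of the sequence from the logarithmic derivatives of the series. This mechanism turns elliptic units into $p$-adic $L$-functions. It is still the basic local tool in recent work such as \cite{GI,SV}.

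If $p$ is inert or ramified, the local tower is dihedral over $\Qp$. It lies in a Lubin--Tate tower, but with infinite index, and Coleman's theorem for the larger tower does not descend. Indeed, a sequence has many lifts to that tower, and their logarithmic derivatives transform by powers of the Lubin--Tate character, which are not anticyclotomic. Berger \cite{Be16} extended Coleman's construction to towers obtained by iterating a polynomial, but he also showed that the Galois towers of this kind come from relative Lubin--Tate groups.

The local theory at non-split primes has therefore been built by other means. Rubin's conjecture on local units \cite{Ru87} was proved for $p\ge5$ by Burungale, Kobayashi and Ota \cite{BKO}. Ramified primes and the prime $2$ were treated recently in \cite{BKNO} and \cite{BKe}. These results describe the module structure of a self-dual twist, and they do not interpolate individual sequences. To our knowledge the problem of finding a Coleman theory for the non-split anticyclotomic tower has remained open, without even a conjectural answer. We solve it here.

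Let $K/\Qp$ be a quadratic field extension. Let $H/\Qp$ be unramified of even degree, with ring of integers $\cO$ and Frobenius $\varphi$. Let $L_n$ be the compositum of $H$ with the abelian extension of $K$ whose norm group is $\Qp^\times(\Zp+p^n\cO_K)^\times$, and put $\cU:=\varprojlim L_n^\times$, the limit being taken along the norm maps.

The ring that replaces $\cO[[T]]$ is a completed local ring of the modular stack $X_0(p)$ at a supersingular point,
\[
A=\cO[[x,y]]/(\Phi),\qquad \Phi\equiv(x-y^p)(y-x^p)\pmod p .
\]
Gross's quasi-canonical liftings \cite{Gr86} give points $z_n$ of $A$ with values in $L_n$. The Hecke correspondence $U_p$ gives a multiplicative operator $\cN$ on $A$. We put
\[
\cC:=\{f\in A[(y-x^p)^{-1}]^\times : \cN f=f^\varphi\}.
\]
Let $\chi$ be the quotient of the Lubin--Tate character by its conjugate, and let $\varepsilon$ be the cyclotomic character. Twisting the Kummer classes of $u\in\cU$ gives classes $\Tw_{k,m}(u)\in H^1(L_m,K(\varepsilon\chi^{-k}))$. For $f\in\cC$ let $\delta_{k,m}(f)\in L_m$ be the $k$-th coefficient of its logarithmic derivative at $z_m$. The normalizations are fixed in Section~\ref{sec:form}, where the following result is restated as Theorem~\ref{main}.

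\begin{mainthm}
For every $u=(u_n)\in\cU$ there is a unique $\Col_u\in A[1/p]$ with
\[
\Col_u^{\varphi^{1-n}}(z_n)=u_n\qquad\text{for all }n\ge1 ,
\]
and $u\mapsto\Col_u$ is an isomorphism from $\cU$ onto $\cC$. Moreover, $\chi$ has a period $\Omega\in\BdR$ such that
\[
\exp^*(\Tw_{k,m}(u))=\delta_{k,m}(\Col_u)\,\Omega^kt^{-1}
\]
for all $u\in\cU$ and all $k,m\ge1$.
\end{mainthm}

\begin{remark}
There is no restriction on $p$ or on the ramification of $K$. The group $\cC$ does not involve $K$, so one group describes the towers of all quadratic extensions of $\Qp$ (Corollary~\ref{cor:D}). The interpolation also holds for the formal group of an ordinary elliptic curve (Corollary~\ref{cor:ord}). We do not treat points of formal groups of greater height.
\end{remark}

The closest earlier results are the following. The use of functions on modular curves at quasi-canonical points to produce compatible systems in this tower is the key step of \cite{BKO}. Our theorem is a converse for the multiplicative group: every compatible system arises from a function on the annulus. Kato \cite{Ka99} and Tsuji \cite{Ts04} proved reciprocity laws in which one differentiates along a moduli space, and Tsuji's law concerns twists of the kind considered here. Their formulas are written in terms of compatible systems of functions on coverings of the moduli space. Our law is of the same type. Its new feature is that it uses a single function, canonically attached to an arbitrary element of $\cU$. The relation between quasi-canonical liftings and the special fibre of the deformation space was studied by Yu \cite{Yu95}.

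The proof has two ingredients, both given in Section~\ref{sec:tools}. The first adapts Coleman's norm operator to a correspondence. His congruence $\cN f\equiv f^\varphi$ holds on only one of the two branches of $A/pA$. We show that $\cN$ is contracting on the other branch, and this is enough to determine its fixed points. The second ingredient is a canonical lift of the points $z_n$ to $\BdR$ that is bounded uniformly in $n$. In Section~\ref{sec:proof} we evaluate $\Col_u$ at these lifts, following the pattern of the cyclotomic reciprocity laws of \cite{B.K,Cz98}.

\paragraph{Notation}
We write $C$ for the completion of an algebraic closure of $\Qp$, and $v$ for its valuation with $v(p)=1$. For a finite extension $L/\Qp$ we write $\cO_L$ for its ring of integers and $G_L$ for its absolute Galois group. The residue field of $H$ is $\kappa$, and $\varphi$ acts on power series through their coefficients. The non-trivial automorphism of $K$ is $\gamma\mapsto\bar\gamma$.

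We use Fontaine's rings $A_{\inf}\subset\BdR$ and the map $\theta\colon\BdR\to C$; see \cite{Fo94}. Finite extensions of $\Qp$ are viewed as subfields of $\BdR$. For $\alpha\in\cO_C$ we let $[\alpha^\flat]\in A_{\inf}$ be the Teichm\"uller lift of a chosen compatible system of $p$-power roots of $\alpha$. We fix a generator $\zeta$ of $\Zp(1)$ and put $t=\log[\zeta]$. All cohomology is continuous.

\section{Formulation of the Main Theorem}\label{sec:form}

\subsection{The supersingular annulus and its norm operator}

Fix a supersingular elliptic curve over $\F_p$ whose Frobenius endomorphism $\Pi$ satisfies $\Pi^2=-p$, and let $\cG$ be its formal group. The endomorphism ring of $\cG$ over $\F_{p^2}$ is the maximal order $\cO_D$ of the quaternion division algebra over $\Qp$. By \cite{LT66} the universal deformation ring of $\cG$ is $\Zp[[x]]$.

For $\gamma\in\cO_D^\times$ and a deformation $X$, let $\gamma X$ be the deformation for which $\gamma$ lifts to an isomorphism $X\to\gamma X$. In the coordinate $x$ this action is given by a series $[\gamma]\in W(\F_{p^2})[[x]]$. Conjugation by $\Pi$ is the Frobenius action on $\cO_D$, so $[\Pi\gamma\Pi^{-1}]=[\gamma]^\varphi$.

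We call a pair $(X,Y)$ of deformations an \emph{edge} if $\Pi$ lifts to an isogeny $X\to Y$. We denote the coordinates of $X$ and $Y$ by $x$ and $y$, and put
\[
a:=x-y^p,\qquad b:=y-x^p .
\]
The following form of Kronecker's congruence is well known.

\begin{lemma}\label{kron}
There is a unit $\eta\in\Zp[[x,y]]^\times$ such that the edges are the zeros of $\Phi:=ab+p\eta$. The ideal $(\Phi)\subset\cO[[x,y]]$ is stable under $(x,y)\mapsto(y,x)$ and under $(x,y)\mapsto([\gamma](x),[\gamma]^\varphi(y))$ for $\gamma\in\cO_D^\times$.
\end{lemma}

\begin{proof}
By rigidity of homomorphisms, edges are represented by a quotient of $\Zp[[x,y]]$. If an isogeny lifts $\Pi$, so does the negative of its dual. If $(X,Y)$ is an edge, so is $(\gamma X,\Pi\gamma\Pi^{-1}Y)$. This gives the two symmetries.

An edge is the same as a deformation with a finite flat subgroup of order $p$. By the Serre--Tate theorem and \cite[Thm.~5.1.1]{KM85}, the representing ring is regular and free of rank $p+1$ over $\Zp[[x]]$. It is therefore cut out by one series $\Phi\notin(p,x,y)^2$. In characteristic $p$ the relative Frobenius $X\to X^{(p)}$ is an edge. Hence $b$, and by symmetry $a$, divides $\Phi$ modulo $p$. Comparing Weierstrass degrees in $y$, we can scale $\Phi$ so that $\Phi=ab+p\eta$. Then $\eta$ is a unit because $\Phi\notin(p,x,y)^2$.
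\end{proof}

Put $A:=\cO[[x,y]]/(\Phi)$, and put $\gamma^*f:=f([\gamma](x),[\gamma]^\varphi(y))$ for $f\in A$. The ring $A$ is regular local, with maximal ideal $\fm=(x,y)=(a,b)$. We have
\[
ab\in pA^\times,\qquad A/aA=\kappa[[y]],\qquad A/bA=\kappa[[x]],\qquad A[1/b]^\times=b^{\mathbb Z}\times A^\times .
\]
The partial derivatives $\Phi_x$ and $\Phi_y$ are congruent modulo $p$ to $b$ and $a$. Since $p\in abA$, it follows that
\begin{equation}\label{partials}
\Phi_x\in bA^\times,\qquad \Phi_y\in aA^\times .
\end{equation}

As $\Phi(y,x)=0$ in $A$, we can write $\Phi(y,z)=(z-x)\Psi(z)$ with $\Psi\in A[[z]]$. The zeros of $\Psi$ are the edges that leave $y$, other than the edge back to $x$. From the shape of $\Phi$ we read off
\begin{equation}\label{Psi}
\begin{gathered}
\Psi(z)\equiv y-z^p\pmod a,\qquad \Psi(0)\equiv y\pmod{\fm^2},\\
\Psi(z)\equiv-(x-z)^{p-1}(z-x^{p^2})\pmod b .
\end{gathered}
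\end{equation}
By Weierstrass preparation, $A':=A[[z]]/(\Psi)$ is free of rank $p$ over $A$.

\begin{definition}
The \emph{norm operator} is given by $\cN f:=N_{A'/A}(f(y,z))$ for $f\in A$.
\end{definition}

The operator $\cN$ is multiplicative and commutes with $\varphi$. Up to a unit, $\cN b=N_{A'/A}(z-y^p)$ equals $\Psi(y^p)$, and $-a\Psi(y^p)=\Phi(y,y^p)\in pA^\times$. So $\cN b\in bA^\times$, and $\cN$ extends to an endomorphism of $A[1/b]^\times$. We put
\[
\cC:=\{f\in A[1/b]^\times:\cN f=f^\varphi\}.
\]

\subsection{Quasi-canonical points}

We recall the construction of \cite{Gr86}. Put $L_0:=HK$. Fix an embedding $\cO_K\to\cO_D$ for which $\cO_K$ acts on the Lie algebra of $\cG_\kappa$ through $\cO_K\subset\cO_{L_0}\to\kappa$. Then $\cG_\kappa$ is a formal $\cO_K$-module of height one, and as such it has a unique lift $X_0$ to $\cO_{L_0}$. The Tate module of $X_0$ is free of rank one over $\cO_K$. The Galois action on it is a character $\psi\colon G_{L_0}\to\cO_K^\times$, which maps inertia onto $\cO_K^\times$.

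Choose a generator of the Tate module. Let $X_n$ be the quotient of $X_0$ by the cyclic group of order $p^n$ generated by its image in $X_0[p^n]$. We regard $X_n$ as a deformation of $\cG$ in such a way that $X_0\to X_n$ lifts $\Pi^n$. Its endomorphism ring is $\Zp+p^n\cO_K$. If $L_n$ is the field of definition of the cyclic group over $L_0$, then $L_n/L_0$ is totally ramified, and $\psi$ induces
\[
\Gal(L_n/L_0)\simeq\cO_K^\times/(\Zp+p^n\cO_K)^\times .
\]
For $n\ge1$ this group has order $(p+1)p^{n-1}$ if $K$ is unramified, and $p^n$ if $K$ is ramified.

These are the fields of the introduction. Indeed, the Frobenius endomorphism of $\cG_\kappa$ is a power of $-p$. By Lubin--Tate theory, $\psi$ therefore maps the Artin symbol of $\alpha\in L_0^\times$ into $\Qp^\times N_{L_0/K}(\alpha)^{-1}$.

Let $x_n\in L_n$ be the coordinate of $X_n$. For $n\ge1$ the pair $z_n:=(x_{n-1},x_n)$ is an edge, so elements of $A[1/p]$ can be evaluated at $z_n$.

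\subsection{Taylor coefficients and twists}

The group $\cO_K^\times$ fixes $x_0$. The tangent space at $x_0$ is $\mathrm{Hom}(\omega_{X_0^\vee},\mathrm{Lie}\,X_0)$, and $\gamma\in\cO_K^\times$ acts on it by $\gamma/\bar\gamma$. This character has infinite order and the group is abelian, so the action can be formally linearized. That is, there is a unique series $\bx_0(w)=x_0+w+\dots\in L_0[[w]]$ with
\begin{equation}\label{lin}
[\gamma](\bx_0(w))=\bx_0\big((\gamma/\bar\gamma)w\big)\qquad\text{for all }\gamma\in\cO_K^\times .
\end{equation}
By \eqref{partials} we have $\Phi_y(z_n)\ne0$. Hence there are unique series $\bx_n\in L_n[[w]]$ with $\bx_n(0)=x_n$ and $\Phi(\bx_{n-1},\bx_n)=0$.

\begin{definition}
For $f\in\cC$ and $n\ge1$ we define $\delta_{k,n}(f)\in L_n$ by
\[
w\frac{d}{dw}\log f^{\varphi^{1-n}}(\bx_{n-1}(w),\bx_n(w))=\sum_{k\ge1}\delta_{k,n}(f)\,w^k .
\]
\end{definition}

Put $\chi:=\psi/\bar\psi$. Let $T_k=\cO_Ke_k$ be the module on which $G_{L_0}$ acts by $\varepsilon\chi^{-k}$, and put $V_k:=T_k[1/p]$. For $u\in\cU$ define $c_n\colon G_{L_n}\to\Zp$ by $\sigma[u_n^\flat]=[\zeta]^{c_n(\sigma)}[u_n^\flat]$, extending the notation $[\,\cdot^\flat]$ multiplicatively to $C^\times$. We have $\chi\equiv1\pmod{p^n}$ on $G_{L_n}$, so $c_ne_k$ is a cocycle with values in $T_k/p^n$. We put
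\[
\Tw_{k,m}(u):=\big(\mathrm{cor}_{L_n/L_m}[c_ne_k]\big)_{n\ge m}\in\varprojlim_nH^1(L_m,T_k/p^n)=H^1(L_m,T_k).
\]
We normalize the dual exponential as in \cite[Ch.~II, \S1.2]{Ka93}. Thus $\exp^*(c)$ is the element $d\in(\BdR\otimes_{\Qp}V_k)^{G_{L_m}}$ for which $c$ and $\sigma\mapsto\log\varepsilon(\sigma)\,d$ have the same class in $H^1(L_m,\BdR\otimes_{\Qp}V_k)$. For $k\ge1$ the summand belonging to the conjugate embedding of $K$ has no invariants, so $d$ lies in $\BdR\otimes_KV_k$.

\subsection{Statement of the Main Theorem}

\begin{theorem}\label{main}
Let $p$ be any prime and $K$ any quadratic field extension of $\Qp$.
\begin{enumerate}[label=\alph*)]
\item For each $u\in\cU$ there is a unique $\Col_u\in A[1/p]$ with $\Col_u^{\varphi^{1-n}}(z_n)=u_n$ for all $n\ge1$. The map $u\mapsto\Col_u$ is an isomorphism $\cU\to\cC$.
\item For $\sigma\in G_{L_0}$ one has $\Col_{\sigma u}=\psi(\sigma)^*\Col_u$.
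\item There is a generator $\Omega$ of $\Fil^1\BdR$, with $\sigma\Omega=\chi(\sigma)\Omega$ for $\sigma\in G_{L_0}$, such that
\begin{equation}\label{law}
\exp^*(\Tw_{k,m}(u))=\delta_{k,m}(\Col_u)\,\Omega^kt^{-1}\otimes e_k
\end{equation}
for all $u\in\cU$ and all $k,m\ge1$.
\end{enumerate}
\end{theorem}

The period $\Omega$ is constructed in Proposition~\ref{period}. Since $m$ is arbitrary, \eqref{law} also covers twists by characters of finite order of $\Gal(L_m/L_0)$. Negative $k$ give nothing new, because $V_{-k}\simeq V_k$ over $\Qp$.

\begin{corollary}\label{cor:D}
The maps $\gamma^*$ for $\gamma\in\cO_D^\times$ preserve $\cC$. Hence the groups $\cU$ attached to the various quadratic fields $K$, with their Galois actions, are the restrictions of a single $\cO_D^\times$-module to the subgroups $\cO_K^\times$.
\end{corollary}

Now let $\mathcal F$ be a one-dimensional formal group of height one over $\Zp$. Choose an isomorphism $\vartheta\colon\mathcal F\to\hat{\mathbb G}_m$ over $W(\bar\F_p)$, and define $\alpha\in\Zp^\times$ by $\vartheta^\varphi=\vartheta\circ[\alpha]_{\mathcal F}$.

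\begin{corollary}\label{cor:ord}
Suppose that points $P_n\in\mathcal F(L_n)$ satisfy $\Tr_{L_{n+1}/L_n}P_{n+1}=\alpha P_n$ for $n\ge1$. Then there is a unique $f\in\fm$ with $f^{\varphi^{1-n}}(z_n)=P_n$ for all $n\ge1$.
\end{corollary}

For an ordinary elliptic curve, $\alpha$ is the unit root of Frobenius, and this trace relation is the one satisfied by $p$-stabilized Heegner points.

\begin{example}
View an edge as an isogeny $\lambda\colon E\to E'$ of elliptic curves, and put $g:=\Delta(E',\omega')/\Delta(E,\lambda^*\omega')\in b^{12}A^\times$. By the product expansion of $\Delta$, the product of $g$ over all $p+1$ edges leaving a given curve is $(-1)^{p-1}p^{12}$. On the reversed edge $g$ takes the value $p^{12}/g$. Hence $(-1)^{p-1}g\in\cC$. So, up to this sign, the Coleman series of the classical sequence of $\Delta$-quotients is the modular unit $g$ itself, for every $K$.
\end{example}

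\section{The norm operator and the period of the tower}\label{sec:tools}

\subsection{Basic properties of the tower}

Put $d_n:=[L_n:H]$. The extension $L_n/H$ is totally ramified, and $d_n\ge3$ for $n\ge1$. The first assertion of the next lemma is due to Gross \cite{Gr86}. We include the proof because we need the minimal polynomials.

\begin{lemma}\label{tower}
Let $n\ge1$.
\begin{enumerate}[label=\alph*)]
\item Both $x_n$ and $b(z_n)$ are prime elements of $L_n$, and $a(z_n)\in(p/x_n)\cO_{L_n}^\times$. Evaluation at $z_n$ induces an isomorphism $\kappa[[y]]/(y^{d_n-1})\simeq\cO_{L_n}/(p/x_n)$.
\item For $f\in A$ one has $(\cN f)(z_n)=N_{L_{n+1}/L_n}f(z_{n+1})$.
\item $\Tr_{L_{n+1}/L_n}(\cO_{L_{n+1}})\subset(p/x_n)\cO_{L_n}$.
\item For $f\in\cC$ one has $\Tr_{L_{n+1}/L_n}\delta_{k,n+1}(f)=\delta_{k,n}(f)$.
\item For $\sigma\in G_{L_0}$ and all $i\ge0$ one has $\sigma x_i=[\psi(\sigma)]^{\varphi^i}(x_i)$.
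\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $K$ is unramified. Then $x_0\in p\cO$, and $\Phi(x_0,y)$ is a unit times an Eisenstein polynomial of degree $p+1$. So $x_1$ is a prime element of $L_1$.

Suppose that $K$ is ramified. Let $x_{-1}\in L_0$ be the coordinate of the quotient of $X_0$ by the kernel of a prime element of $\cO_K$. This quotient has endomorphism ring $\cO_K$. Since $\Phi(x_{-1},x_0)=0$ and $d_0=2$, we have $v(x_{-1}x_0)=1$. So $x_0$ is a prime element of $L_0$.

We continue by induction, starting from $n=1$ or $n=0$ respectively. Let $x_n$ be a prime element of $L_n$. We have $x_{n+1}\ne x_{n-1}$, because the endomorphism rings differ. So $x_{n+1}$ is a zero of the specialization of $\Psi$ at $(x_{n-1},x_n)$. By \eqref{Psi} this specialization is a unit times an Eisenstein polynomial of degree $p$. Hence $x_{n+1}$ is a prime element of $L_{n+1}$, and
\[
A'\otimes_{A,z_n}\cO_{L_n}=\cO_{L_{n+1}} .
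\]
Together with $ab\in pA^\times$ this gives a) and b). By \eqref{Psi} we have $A'/aA'=\kappa[[z]]$ with $y=z^p$, so $\Tr_{A'/A}(A')\subset aA$. This gives c).

In the same way, the base change of $A'$ along $(\bx_{n-1},\bx_n)\colon A\to L_n[[w]]$ is $L_{n+1}[[w]]$, with $z\mapsto\bx_{n+1}$. So b) also holds for the Taylor series. Taking logarithmic derivatives gives d).

Finally, $\gamma=\psi(\sigma)$ is an automorphism of $X_0$. It maps the kernel of $X_0\to X_i$ to the conjugate of this kernel under $\sigma$. It therefore induces an isomorphism $X_i\to\sigma X_i$ that lifts $\Pi^i\gamma\Pi^{-i}$. This is e).
\end{proof}

\subsection{Fixed points of the norm operator}

For $f\in A[1/b]$ we write $\bar f\in\kappa((y))$ for its reduction modulo $a$.

\begin{proposition}\label{fixed}
One has $\cN f\equiv f^\varphi\pmod a$ for all $f\in A$. The map $f\mapsto\bar f$ is an isomorphism $\cC\to\kappa((y))^\times$.
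\end{proposition}

\begin{proof}
In $A'/aA'=\kappa[[z]]$ the element $f(y,z)$ is $\bar f(z)$. Its norm is $\bar f(z)^p=\bar f^\varphi(y)$, which proves the congruence.

Reduction maps $A[1/b]^\times$ onto $\kappa((y))^\times$, with kernel $1+aA$. By the congruence, the homomorphism
\[
\mathcal D(f):=f/(\cN f)^{\varphi^{-1}}
\]
maps $A[1/b]^\times$ into $1+aA$. Its kernel is $\cC$. It is therefore enough to show that $\mathcal D$ is bijective on $1+aA$. This group is complete for the filtration
\[
U_0\supset W_1\supset U_1\supset W_2\supset\cdots,\qquad U_i:=1+p^iaA,\quad W_i:=1+p^iA .
\]
We show that $\cN$ preserves the filtration and that $\mathcal D$ is bijective on each graded piece.

For $i\ge1$ and $g\in A$ we have
\begin{equation}\label{linear}
\cN(1+p^ig)\equiv1+p^i\,\Tr_{A'/A}\,g(y,z)\pmod{p^{i+1}} .
\end{equation}
The trace lies in $aA$. So $\cN W_i\subset U_i$, and $\mathcal D$ is the identity on $W_i/U_i$. We also know that $\cN U_0\subset U_0$.

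Since $aA\cap bA=pA$, reduction modulo $b$ identifies $aA/pA$ with $x\kappa[[x]]$. It sends $g$ to $\tilde g(x):=g(x,x^p)$. This identifies $U_0/W_1$ with $1+x\kappa[[x]]$, and $U_i/W_{i+1}$ with $x\kappa[[x]]$ for $i\ge1$. Let $g\in aA$. By the last congruence in \eqref{Psi}, multiplication by $g(y,z)$ on $A'/bA'$ has the eigenvalues
\[
g(x^p,x)=0\quad(p-1\text{ times}),\qquad g(x^p,x^{p^2})=\tilde g(x^p)\quad(\text{once}).
\]
Hence $\cN(1+g)\equiv1+\tilde g(x^p)$ and $\Tr_{A'/A}\,g(y,z)\equiv\tilde g(x^p)$ modulo $b$. In view of \eqref{linear}, $\cN$ acts on every $U_i/W_{i+1}$ by the substitution $x\mapsto x^p$. So $\varphi^{-1}\cN$ is topologically nilpotent on these groups, and $\mathcal D$ is bijective on them.
\end{proof}

\begin{remark}
The second variable cannot be dispensed with. Suppose that $f\in\cO[[y]]^\times$ lies in $\cC$. Reducing $\cN f=f^\varphi$ modulo $b$ gives $\bar f(x)^{p-1}\bar f(x^{p^2})=\bar f(x)^p$. So $\bar f$ is constant, and $f$ is a root of unity by Proposition~\ref{fixed}. By Theorem~\ref{main}, no other norm-coherent sequence of units is interpolated by a series in $\cO[[y]]$ at the points $x_n$.
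\end{remark}

\subsection{Lifting the tower to $\BdR$}

Fix $k\ge1$ and put $B:=\BdR/\Fil^{k+1}$. This is a $\Qp$-Banach algebra, in which the image $R_0$ of $A_{\inf}$ is an open bounded subring. Let $\xi$ generate the kernel of $\theta$ on $A_{\inf}$, and put
\[
R:=R_0[\xi/p^2],\qquad J:=(\xi/p^2)R,\qquad S:=R_0+pJ .
\]
Then $S\subset R$ are open, bounded, Galois stable subrings of $B$ that contain $\cO$. We have $S\cap\Fil^1=pJ$. A power series over $\cO$ can be evaluated at elements of $S$ whose images under $\theta$ have positive valuation, and its value lies in $S$.

We have $[p^\flat]\in p(1+J)$. If $s\in S$ and $v(\theta s)\le1$, then $[(\theta s)^\flat]$ divides $[p^\flat]$, and $s-[(\theta s)^\flat]\in pJ$. Therefore
\begin{equation}\label{teich}
s\in[(\theta s)^\flat]\,(1+J)\qquad\text{for }s\in S\text{ with }v(\theta s)\le1 .
\end{equation}
In particular, divisibility in $R$ among such elements is decided by $v\circ\theta$.

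\begin{lemma}\label{chain}
There is a unique sequence $(\tilde x_n)_{n\ge0}$ in $S$ such that $\theta(\tilde x_n)=x_n$ for $n\ge0$ and $\Phi(\tilde x_{n-1},\tilde x_n)=0$ for $n\ge1$.
\end{lemma}

\begin{proof}
Let $n\ge1$. By \eqref{partials} and Lemma~\ref{tower},
\[
v(\Phi_x(z_n))=1/d_n\le1/3,\qquad v(\Phi_y(z_n))=1-1/d_n\ge2/3 .
\]
If $(r,s)$ and $(r',s')$ are lifts of $z_n$ to $S$, then divided differences give
\begin{equation}\label{divided}
\Phi(r,s)-\Phi(r',s')=D_1\,(r-r')+D_2\,(s-s'),
\end{equation}
where $D_1,D_2\in S$ lift $\Phi_x(z_n)$ and $\Phi_y(z_n)$.

\medskip\noindent{\bf Claim 1:} Every lift $s\in S$ of $x_n$ extends to a zero $(r,s)\in S^2$ of $\Phi$ that lifts $z_n$.

Choose a lift $(r',s')\in R_0^2$ of $z_n$, and put $D:=\Phi_x(r',s)$. By \eqref{teich}, $D$ divides $p$ in $R$, and it divides every lift of $\Phi_y(z_n)$ to $S$. We have $\Phi(r',s')\in\xi R_0\subset p^2J$ and $s-s'\in pJ$. So \eqref{divided} gives $\Phi(r',s)\in D\,pJ$. For $h\in pJ$ we can write
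\[
\Phi(r'+h,s)=\Phi(r',s)+Dh+h^2Q(h)
\]
with a fixed polynomial $Q$ over $R$. The map $h\mapsto-D^{-1}(\Phi(r',s)+h^2Q(h))$ preserves $pJ$, and it is contracting for the finite filtration $\Fil^i$. Let $h$ be its fixed point. Then $r=r'+h$ proves the claim.

\medskip\noindent{\bf Claim 2:} Let $(s_i)_{0\le i\le N}$ and $(s_i')_{0\le i\le N}$ be finite sequences with the properties in the lemma. Then $s_i-s_i'\in p^{\lfloor(N-i)/3\rfloor}J$.

By \eqref{divided} we have $s_{n-1}-s_{n-1}'=-(D_2/D_1)(s_n-s_n')$. By \eqref{teich}, $D_2/D_1$ is a unit of $R$ times an element $[c^\flat]$ with $v(c)\ge1/3$. A product of three such factors lies in $pR$. Since $s_N-s_N'\in J$, the claim follows.

\medskip
Claim 1 produces a finite sequence from any lift of $x_N$ to $S$. By Claim 2 these sequences converge termwise as $N\to\infty$, and their limit is the only infinite sequence.
\end{proof}

By uniqueness the sequences for different $k$ are compatible. They therefore define elements $\tilde x_n\in\BdR$.

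\begin{proposition}\label{period}
Define $\Omega\in\Fil^1\BdR$ by $\bx_0(\Omega)=\tilde x_0$. Then $\tilde x_n=\bx_n(\Omega)$ for all $n$, one has $\sigma\Omega=\chi(\sigma)\Omega$ for $\sigma\in G_{L_0}$, and $\Omega\notin\Fil^2$.
\end{proposition}

\begin{proof}
The first assertion follows by induction from the uniqueness in Hensel's lemma, since $\Phi_y(z_n)\ne0$.

Let $\gamma=\psi(\sigma)$. By Lemma~\ref{kron} and Lemma~\ref{tower}~e), the sequence $\sigma^{-1}([\gamma]^{\varphi^n}(\tilde x_n))$ has the properties in Lemma~\ref{chain} for every $k$. Hence $\sigma\tilde x_0=[\gamma](\tilde x_0)$. By \eqref{lin} this says that $\bx_0(\sigma\Omega)=\bx_0(\chi(\sigma)\Omega)$, and the second assertion follows.

Suppose that $\Omega\in\Fil^2$, and take $k=1$. Then $\tilde x_n=x_n$ in $B$, so $[x_n^\flat]-x_n\in pJ=(\xi/p)\cO_C$. Let $E_n$ be the minimal polynomial of $x_n$ over $H$. It is an Eisenstein polynomial, so $E_n([x_n^\flat])$ generates $\xi A_{\inf}$. In $B$ we have
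\[
E_n([x_n^\flat])=E_n'(x_n)\,([x_n^\flat]-x_n).
\]
It follows that $v(E_n'(x_n))\le1$ for all $n$. But $E_n'(x_n)$ generates the different of $L_n/H$, and by Lemma~\ref{tower}~c) this different has valuation at least $2(n-1)/3$. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{The interpolation theorem}

We begin with the uniqueness in a). Let $f\in A[1/p]$ be non-zero. Write $f=a^ib^jg$ with $i,j\in\mathbb Z$ and $g\in A\setminus aA$. As soon as $d_n-1$ exceeds the order of $\bar g\in\kappa[[y]]$, Lemma~\ref{tower}~a) shows that $f^{\varphi^{1-n}}(z_n)\ne0$. So an element of $A[1/p]$ is determined by these values.

By Lemma~\ref{tower}~b), the rule $f\mapsto(f^{\varphi^{1-n}}(z_n))_n$ defines a homomorphism $\mathrm{ev}\colon\cC\to\cU$. It remains to show that $\mathrm{ev}$ is surjective. The element of $\cC$ with reduction $y$ lies in $bA^\times$, so it maps to a sequence of prime elements. The normalized valuation of $u_n$ does not depend on $n$. We may therefore assume that $u$ is a sequence of units.

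Choose $h_n\in\cO[[y]]^\times\subset A$ with $h_n^{\varphi^{1-n}}(x_n)=u_n$. By Lemma~\ref{tower}~b) and the congruence in Proposition~\ref{fixed},
\[
u_n=(\cN h_{n+1}^{\varphi^{-n}})(z_n)\equiv h_{n+1}^{\varphi^{1-n}}(x_n)\pmod{p/x_n}.
\]
Hence $\bar h_{n+1}\equiv\bar h_n\pmod{y^{d_n-1}}$, and the $\bar h_n$ converge in $\kappa[[y]]^\times$. This step is the usual construction of the field of norms \cite{Win83}. Let $f\in\cC$ be the element that reduces to the limit, and put $u':=u/\mathrm{ev}(f)$. Then $u_n'\equiv1\pmod{p/x_n}$.

Put $c:=p/x_1$. This element has positive valuation and divides every $p/x_n$. Suppose that $u_n'\equiv1\pmod{c^i}$ for all $n$, as is the case for $i=1$. Writing $u_{n+1}'=1+c^i\beta$, we get from Lemma~\ref{tower}~c) that
\[
u_n'=N_{L_{n+1}/L_n}(1+c^i\beta)\equiv1+c^i\,\Tr_{L_{n+1}/L_n}\beta\equiv1\pmod{c^{i+1}} .
\]
By induction $u'=1$. This proves a).

The series $[\gamma]$ is fixed by $\varphi^2$. So Lemma~\ref{tower}~e) shows that $\psi(\sigma)^*\Col_u$ interpolates $\sigma u$, and b) follows from uniqueness.

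\subsection{The reciprocity law}

Let $\Omega$ be as in Proposition~\ref{period}. Both sides of \eqref{law} are homomorphisms in $u$, so we may assume that $f:=\Col_u$ lies in $A^\times$ or in $bA^\times$. Both sides are compatible with traces in $m$, by Lemma~\ref{tower}~d). So we may also assume that $m\ge2$. Put $L_\infty:=\bigcup L_n$. Then $\Gal(L_\infty/L_m)\simeq\Zp$. Fix a generator $\tau$ of this group, so that $\tau_n:=\tau^{p^{n-m}}$ generates $\Gal(L_\infty/L_n)$. We abbreviate $\delta_{j,n}:=\delta_{j,n}(f)$.

Let $M$ be the space $\Fil^1B=\Fil^1\BdR/\Fil^{k+1}$ with its Galois action twisted by $\chi^{-k}$. The rule $\beta\otimes e_k\mapsto\beta t$ defines an equivariant map $\BdR\otimes_KV_k\to M$. The element $\omega:=\theta(\Omega/t)\in C^\times$ satisfies $\sigma\omega=\chi(\sigma)\varepsilon(\sigma)^{-1}\omega$. This has two consequences. First, the graded pieces of $M$ are $C(j-k)$ for $1\le j\le k$. Second, $\log\chi-\log\varepsilon$ is the coboundary of $\log\omega$. By Tate's computation of $H^0$ and $H^1$ of $C(j)$ in \cite[\S3.3]{Ta67}, the group $H^1(L_m,M)$ is therefore one-dimensional over $L_m$, with basis
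\[
[\Omega^k\log\varepsilon]=[\Omega^k\log\chi].
\]
So it suffices to show that $\Tw_{k,m}(u)$ maps to $\delta_{k,m}[\Omega^k\log\chi]$ in $H^1(L_m,M)$.

The coboundaries form a subspace of finite codimension in the Banach space of cocycles, and they are the image of a bounded operator. So they form a closed subspace, and the map from cocycles to $H^1(L_m,M)$ is continuous.

\medskip\noindent{\bf Step 1: The Kummer cocycle.}
Put $\tilde u_n:=f^{\varphi^{1-n}}(\tilde x_{n-1},\tilde x_n)\in S$. This is a lift of $u_n$, and $v(u_n)\le1$. By \eqref{teich},
\[
\beta_n:=\log([u_n^\flat]/\tilde u_n)\in\tfrac1{k!}J .
\]
Choose $r$ so large that the lattice $\Lambda:=p^{-r}\cO_KJ\subset M$ contains $t$ and $\frac1{k!}J$. It is important that $\Lambda$ does not depend on $n$. By Proposition~\ref{period} and the definition of $\delta_{j,n}$, we have in $B$
\[
\log([u_n^\flat]/u_n)=\beta_n+\sum_{j=1}^k\frac{\delta_{j,n}}j\,\Omega^j .
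\]
Apply $\sigma-1$ for $\sigma\in G_{L_n}$, using the untwisted action. We obtain
\begin{equation}\label{kummer}
c_n(\sigma)\,t=(\sigma-1)\beta_n+\rho_n(\sigma),\qquad
\rho_n(\sigma):=\sum_{j=1}^k\frac{\chi(\sigma)^j-1}j\,\delta_{j,n}\,\Omega^j .
\end{equation}
It follows that $\rho_n$ takes values in $\Lambda$. By its formula, it is inflated from a cocycle of $\Gal(L_\infty/L_n)$ with values in $\Lambda_\infty:=\Lambda^{G_{L_\infty}}$. On $\Lambda/p^n\Lambda$ the twisted and untwisted actions of $G_{L_n}$ agree. So $[c_ne_k]$ maps to $[\rho_n]$ in $H^1(L_n,\Lambda/p^n\Lambda)$.

\medskip\noindent{\bf Step 2: Corestriction.}
From now on all actions are twisted. Let $N$ be a discrete $p$-primary module for $\Gal(L_\infty/L_m)$. Evaluation at $\tau_n$ identifies $H^1(\Gal(L_\infty/L_n),N)$ with $N/(\tau_n-1)N$. Under these identifications, corestriction is the projection to $N/(\tau-1)N$.

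Let $\rho_n'$ be the cocycle of $\Gal(L_\infty/L_m)$ with values in $\Lambda_\infty$ that satisfies $\rho_n'(\tau)=\rho_n(\tau_n)$. Take $N=\Lambda_\infty/p^n\Lambda_\infty$, and recall that corestriction commutes with inflation. We find that $\Tw_{k,m}(u)$ and $\rho_n'$ have the same image in $H^1(L_m,\Lambda/p^n\Lambda)$. Their classes in $H^1(L_m,M)$ thus differ by the class of a cocycle with values in $p^n\Lambda$. By continuity, the image of $\Tw_{k,m}(u)$ is $\lim_n[\rho_n']$.

\medskip\noindent{\bf Step 3: The limit.}
The cocycle $\rho_n'$ takes values in the finite-dimensional subrepresentation $\bigoplus_{j=1}^kL_n\Omega^j$ of $M$. On the $j$-th summand, $\tau_n$ acts by the scalar $\chi(\tau_n)^{j-k}$. For $j\ne k$ this scalar differs from $1$, so $\tau-1$ is bijective and the summand contributes nothing.

For $j=k$ the cokernel of $\tau-1$ is identified with $L_m\Omega^k$ by $p^{m-n}\Tr_{L_n/L_m}$. By \eqref{kummer} and Lemma~\ref{tower}~d), the class $[\rho_n']$ is therefore that of the homomorphism
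\[
\tau\longmapsto\frac{\chi(\tau)^{kp^{n-m}}-1}{k\,p^{n-m}}\;\delta_{k,m}\,\Omega^k .
\]
As $n\to\infty$ the fraction tends to $\log\chi(\tau)$. So the limit is $\delta_{k,m}[\Omega^k\log\chi]$. This proves c), and with it Theorem~\ref{main}.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The automorphism $\gamma^*$ permutes the two primes $(a)$ and $(b)$ above $p$. It preserves the line spanned by $y$ in $\fm/\fm^2$, so it preserves $(b)$.

By Lemma~\ref{kron}, $[\gamma]^\varphi$ maps the zeros of $\Phi(y,\cdot)$ bijectively to those of $\Phi([\gamma](y),\cdot)$. Removing the zero $x$ and its image, we get
\[
\cN(\gamma^*f)=(\cN f)\big([\gamma]^\varphi(x),[\gamma](y)\big).
\]
If $\cN f=f^\varphi$, the right hand side is $(\gamma^*f)^\varphi$. So $\gamma^*$ preserves $\cC$. The second assertion follows from Theorem~\ref{main}~a) and b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ord}]
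Lemma~\ref{tower}~a)--c) is stable under unramified base change. The proofs of Proposition~\ref{fixed} and Theorem~\ref{main}~a) use nothing else about $\kappa$ except that it is perfect. So these results hold over $W(\bar\F_p)$.

Over this ring, $u_n:=1+\vartheta(\alpha^{1-n}P_n)$ is a norm-coherent sequence of principal units. Put $f:=\vartheta^{-1}(\Col_u-1)$. Since $\vartheta^{\varphi^{1-n}}=\vartheta\circ[\alpha^{1-n}]_{\mathcal F}$, we get $f^{\varphi^{1-n}}(z_n)=P_n$. These values determine $f$, and they lie in $L_n$. Hence $f$ is fixed by $\Gal(\bar\F_p/\kappa)$, and so $f\in\fm$.
\end{proof}

\end{document}
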